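\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ha}{\mathcal H^{n-1}}
\newcommand{\J}{\mathcal J}
\newcommand{\Fl}{\mathfrak F}
\newcommand{\dd}{\mathbf d}
\newcommand{\mm}{\mathbf m}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Surface diffusion with elasticity from flat sets]{The surface diffusion flow with elasticity from Reifenberg flat sets in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

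\begin{abstract}
We prove short time existence and uniqueness for anisotropic surface diffusion with elasticity, without curvature regularization, in every dimension and for every sufficiently Reifenberg flat initial set. This class contains all $C^1$ sets and some fractals, and flatness is necessary for the estimates we obtain. We also show that a stationary set is exponentially stable if and only if it is strictly stable. For analytic surface tensions, it is Lyapunov stable if and only if it is a local minimizer.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A void in a stressed solid changes shape because atoms migrate along its boundary. The same mechanism moves the free surface of a strained film. If the void $F$ lies in a body $\Om\subset\R^n$, the free energy is
\begin{equation}\label{energy}
\J(F)=\int_{\Om\setminus\overline F}Q(E(u_F))\,dx+\int_{\pa F}\varphi(\nu_F)\,d\Ha .
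\end{equation}
Here $u_F$ is the elastic equilibrium, $E(u_F)$ its strain, $Q$ the elastic energy density and $\varphi$ the surface tension. The outer normal velocity $V_t$ of the boundary obeys
\begin{equation}\label{flow}
V_t=\Delta_{\pa F_t}\big(H^\varphi_{F_t}-Q(E(u_{F_t}))\big),
\end{equation}
where $H^\varphi$ is the anisotropic mean curvature.

A version of \eqref{flow} with a curvature regularization was solved by Fonseca, Fusco, Leoni and Morini \cite{FFLM}. Fusco, Julin and Morini removed the regularization, first in the plane \cite{FJM2} and then for $n=3$ and $\varphi=|\cdot|$ \cite{FJM3}. The latter paper is our starting point. It gives short time existence for normal graphs of class $H^3$, and exponential stability of strictly stable stationary sets under perturbations that are small in $H^3$. Kubin \cite{Ku} has since constructed the planar flow by minimizing movements.

More is known without elasticity. Existence holds in all dimensions for $C^{2,\alpha}$ data \cite{EMS} and for $C^{1,\alpha}$ data \cite{LS}. For graphs it holds when the Lipschitz constant is small \cite{KL}, and when the datum is close to a smooth one in the Lipschitz norm \cite{CHN}. The stability of strictly stable sets is proved in \cite{AFJM,DFM,DDKK}, in the last paper under $C^{1,1}$ perturbations.

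Our first result, Theorem~\ref{thm:exist}, solves \eqref{flow} for every $n\ge2$, every smooth elliptic $\varphi$, and every initial set that is $\e$-flat in the sense of Reifenberg below some scale $R$. The threshold for $\e$ depends only on $n$, $\varphi$ and the elasticity tensor. The time of existence is bounded below explicitly in terms of $R$ and the load, and the second fundamental form satisfies
\[
|\nabla^kB_{F_t}|\le C_k\,\e\,t^{-(k+1)/4}.
\]
The theorem covers all $C^1$ sets and, when $n=3$, normal graphs in the critical space $H^2$. It also covers sets of infinite perimeter whose boundary is nowhere a graph. As far as we know, it is new even without elasticity. Flatness is necessary for the estimates of the theorem (Remark~\ref{rm:converse}). If flatness is replaced by a bi-Lipschitz bound, the time of existence has no positive lower bound (Proposition~\ref{prop:sharp}).

Our second result, Theorem~\ref{thm:stab}, determines which stationary sets are stable. Under the natural volume constraints,
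\begin{align*}
\text{Lyapunov stable}&\iff\text{local minimizer of }\J,\\
\text{asymptotically stable}&\iff\text{strict local minimizer of }\J,\\
\text{exponentially stable}&\iff\text{strictly stable}.
\end{align*}
The first two equivalences are proved for analytic $\varphi$, which includes the isotropic case. The perturbations need only be flat and uniformly close to the stationary set, so their energy may be infinite. Degenerate minimizers are relevant in applications, since a periodic film that is not horizontal is never strictly stable.

Let us describe the proofs and their sources. At length scale $r$, the size of the elastic term relative to curvature is $rQ(E(u_F))$. We show that near a flat boundary this is $O(r^{1/2})$, however rough the boundary is at smaller scales. The proof is by compactness, in the spirit of the elliptic theory in Reifenberg domains \cite{BW}. For the flow we follow the plan that Hershkovits \cite{He} used for mean curvature flow: approximate the initial set, prove uniform estimates, and bound the separation of two solutions. His proofs use the maximum principle, which is not available here. We instead reduce both estimates, by blow-up, to a Liouville theorem for a linear equation.

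The stability proof rests on a \L ojasiewicz--Simon inequality \cite{Lo,Si}. This method has been applied to the Willmore flow in \cite{CFS} and to surface diffusion of double bubbles in \cite{GG}. The finite dimensional model for the first two equivalences is due to Absil and Kurdyka \cite{AK}.

The paper is arranged as follows. Section~\ref{sec:prel} fixes the notation and recalls the linear theory. The elastic term is estimated in Section~\ref{sec:elastic}. Sections~\ref{sec:exist} and~\ref{sec:stab} contain the two main theorems, and Section~\ref{sec:films} discusses periodic films. Four auxiliary results are proved in the Appendix.

Two questions are left open. We do not know whether every Lipschitz set, with no smallness condition, generates a solution. We also prove uniqueness only among solutions that are flat for small times.

\section{Preliminaries}\label{sec:prel}

Throughout, $n\ge2$ and $\Om\subset\R^n$ is a bounded open Lipschitz set. We fix a nonempty relatively open set $\pa_D\Om\subset\pa\Om$ and $w_0\in H^1(\Om;\R^n)$. The elasticity tensor $\C$ is a constant, symmetric, positive definite operator on symmetric matrices. We write $Q(A)=\frac12\C A:A$ and $E(u)=\frac12(Du+Du^T)$. The function $\varphi$ is one-homogeneous, positive and smooth away from $0$, and $D^2\varphi(\nu)\xi\cdot\xi>0$ for orthogonal unit vectors $\nu,\xi$.

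A constant is \emph{universal} if it depends only on $n$, $\varphi$ and $\C$. The H\"older exponent is always $\alpha=\frac12$.

\subsection{Geometric preliminaries}

The sets $F$ we consider are open, bounded and nonempty. Let $d_F$ be the signed distance from $\pa F$, negative in $F$, and put
\[
\dd(F,F')=\|d_F-d_{F'}\|_{L^\infty(\R^n)}.
\]
This controls the Hausdorff distance between the boundaries. Since $d_F=\dist(\cdot,F)-\dist(\cdot,\R^n\setminus F)$, it is at most the Hausdorff distance between the sets plus that between their complements.

\begin{definition}
For $s>0$ let
\[
\beta_F(s)=\sup_{x\in\pa F}\ \min_{|e|=1}\ \sup_{y\in B_s(x)}\frac{|d_F(y)-(y-x)\cdot e|}{s}.
\]
We write $F\in\Fl(\e,R)$ if $F\subset\Om$, $\dist(F,\pa\Om)\ge R$, and $\beta_F(s)\le\e$ for $0<s\le R$.
\end{definition}

\begin{remark}\label{rm:examples}
Up to constants this is the usual notion of a Reifenberg flat domain. Indeed, suppose that for every $x\in\pa F$ the set $F$ lies, within $B_{3s}(x)$, between two half-spaces $\{(y-x)\cdot e<\mp\e s\}$. Then $\beta_F(s)\le\e$.

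Thus $\beta_F(s)\to0$ as $s\to0$ if $F$ is of class $C^1$. The same holds for normal graphs of class $W^{2,n-1}$ in a tubular neighborhood of a smooth hypersurface. This is because on a ball $B_s'\subset\R^{n-1}$ a function $h$ differs from an affine one by at most $Cs\|D^2h\|_{L^{n-1}(B'_s)}$. Likewise, given $\e$, all normal graphs over a fixed smooth boundary in $\Om$ with small enough $W^{2,n-1}$ or $W^{1,\infty}$ norm lie in one class $\Fl(\e,R)$. Koch snowflakes with small angles are fractal examples; see \cite{He}.
\end{remark}

For smooth $F$ let $\rho(F)$ be the reach of $\pa F$. This is the largest $\rho$ such that every point of $\{|d_F|<\rho\}$ has a unique nearest point on $\pa F$. In that region $d_F$ is smooth and
\begin{equation}\label{hess}
D^2d_F=B_F(I+d_FB_F)^{-1},
\end{equation}
with the second fundamental form $B_F$ evaluated at the nearest point. We set
\[
\Theta_k(F,r)=\max_{0\le j\le k}r^{j+1}\|\nabla^jB_F\|_\infty .
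\]

\begin{lemma}\label{lm:geo}
\begin{enumerate}
\item[(a)] $|\beta_F(s)-\beta_{F'}(s)|\le2\,\dd(F,F')/s$.
\item[(b)] If $F$ is smooth and $s\le\rho(F)/2$, then $\beta_F(s)\le s/\rho(F)$.
\item[(c)] If $F\in\Fl(\frac1{10},R)$ is smooth, then $\rho(F)\ge\min\{\|B_F\|_\infty^{-1},R/2\}$.
\item[(d)] A smooth family with normal velocity $V_t$ satisfies $\dd(F_a,F_b)\le\int_a^b\|V_t\|_\infty\,dt$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Given $x\in\pa F$, take $x'\in\pa F'$ with $|x-x'|\le\dd(F,F')$. Then $|d_F(x+z)-d_{F'}(x'+z)|\le2\dd(F,F')$ for all $z$.

(b) Use Taylor's formula and \eqref{hess}.

(c) Suppose that $\rho=\rho(F)$ is smaller than both numbers. When the reach is smaller than all radii of curvature, there are $x,y\in\pa F$ with $|x-y|=2\rho$ whose midpoint $z$ satisfies $|d_F(z)|=\rho$ \cite[Theorem~3.4]{Aa}. Flatness at $x$ and scale $2\rho$ gives $|(y-x)\cdot e|\le\rho/5$. It then gives $|d_F(z)|\le\rho/10+\rho/5$, a contradiction.

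(d) Moving boundary points along the normal gives the bound for the unsigned distance. The signed distance can change sign only by passing through zero.
\end{proof}

The next lemma is proved in the Appendix.

\begin{lemma}\label{lm:approx}
If $F\in\Fl(\e,R)$ and $\e\le\e(n)$, there are smooth sets $F^j\in\Fl(C(n)\e,R/2)$ with $\dd(F^j,F)\to0$.
\end{lemma}

A \emph{chart at scale $r$} is a system of coordinates $y=(y',y_n)$ given by $x=x_0+rOy$, with $O$ a rotation. In a chart, lengths (including $d_F$) are measured in units of $r$, and time is $\tau=t/r^4$. The values of strains and stresses are left unchanged. We write $Z_\Lambda=B'_\Lambda\times(-\Lambda,\Lambda)$.

A chart is \emph{tangent} to $\pa F$ if $x_0\in\pa F$ and $Oe_n=\nu_F(x_0)$. In that case \eqref{hess} gives $|d_F-y_n|\le|y|^2r/\rho(F)$ for $r|y|\le\rho(F)/2$.

\begin{lemma}\label{lm:graph}
Let $\Lambda\ge1$ and let $\de$ be small depending on $n$ and $\Lambda$. Let $F$ be smooth with $\rho(F)\ge r/\de$, and suppose that $|d_F-y_n|\le\de$ on $B_{2\Lambda}$ in some chart at scale $r$. Then in $Z_\Lambda$ the set $F$ is a subgraph $\{y_n<h(y')\}$. If moreover $\Theta_k(F,r)\le M\de$, then
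\[
\|d_F-y_n\|_{C^{k+2}(B_{2\Lambda})}+\|h\|_{C^{k+2}(B'_\Lambda)}\le C(n,k,\Lambda,M)\,\de .
\]
\end{lemma}

\begin{proof}
Formula \eqref{hess} and its derivatives bound $D^jd_F$ by $C\de$ for $2\le j\le k+2$. Interpolation gives $|Dd_F-e_n|\le C\de$. Now apply the implicit function theorem.
\end{proof}

\subsection{The energy functional}

Let $F\subset\subset\Om$ be smooth and $U=\Om\setminus\overline F$. The equilibrium $u_F$ minimizes $\int_UQ(E(u))$ among the $u\in H^1(U;\R^n)$ equal to $w_0$ on $\pa_D\Om$. We take $u_F=0$ on components of $U$ that do not touch $\pa_D\Om$. The stress $\sigma=\C E(u_F)$ satisfies $\Div\sigma=0$ in $U$ and $\sigma\nu_F=0$ on $\pa F$. By minimality,
\begin{equation}\label{enbound}
\|E(u_F)\|_{L^2(U)}\le C\|E(w_0)\|_{L^2(\Om)}.
\end{equation}

Given a smooth $G\subset\subset\Om$ with boundary $\Sigma$, and $h$ small in $C^1(\Sigma)$, let $F_h$ be the set near $G$ whose boundary is the image of $X_h(x)=x+h(x)\nu_G(x)$. The following lemma is proved in the Appendix.

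\begin{lemma}\label{lm:analytic}
For $k\ge2$, the map $h\mapsto Q(E(u_{F_h}))\circ X_h$ is real analytic from $\{h\in C^{k,\alpha}(\Sigma):\|h\|_{C^1}<c\}$ to $C^{k-1,\alpha}(\Sigma)$, where $c>0$ does not depend on $k$. The elastic energy of $F_h$ is analytic on the same set.
\end{lemma}

The proof also shows that $u_{F^\lambda}$ is differentiable along any smooth family $F^\lambda$. Its derivative $\dot u=\pa_\lambda u_{F^\lambda}$ lies in $H^1(U)$, is smooth up to $\pa F$, and vanishes on $\pa_D\Om$. Let $\psi$ be the normal velocity of the family. Differentiating the weak equation and using $\sigma\nu_F=0$, we get
\begin{equation}\label{udot}
\int_U\C E(\dot u):E(\phi)\,dx=\int_{\pa F}\psi\,\sigma:E(\phi)\,d\Ha=-\int_{\pa F}\Div_{\pa F}(\psi\sigma)\cdot\phi\,d\Ha
\end{equation}
for all $\phi\in H^1(U)$ that are smooth near $\pa F$ and vanish on $\pa_D\Om$. The first variation is
\begin{equation}\label{firstvar}
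\frac{d}{d\lambda}\J(F^\lambda)=\int_{\pa F}\mu_F\,\psi\,d\Ha,\qquad \mu_F=H_F^\varphi-Q(E(u_F)),
\end{equation}
where $H_F^\varphi=\Div_{\pa F}(D\varphi(\nu_F))$; compare \cite{FJM2,FJM3}.

A \emph{smooth solution} is a smooth family of smooth sets $F_t\subset\subset\Om$ satisfying \eqref{flow}. It preserves the volume enclosed by each component of the boundary, and
\begin{equation}\label{dissip}
\frac d{dt}\J(F_t)=-\mathcal D(t),\qquad\mathcal D(t)=\int_{\pa F_t}|\nabla\mu_{F_t}|^2\,d\Ha .
\end{equation}

\subsection{The flow in coordinates}

Suppose that $F_t$ is the subgraph of $h(\cdot,\tau)$ in a chart at scale $r$, and put
\begin{equation}\label{defq}
q(y',\tau)=r\,Q(E(u_{F_t}))(y',h(y',\tau)).
\end{equation}
Let $W(p)=(1+|p|^2)^{1/2}I-(1+|p|^2)^{-1/2}p\otimes p$. Then \eqref{flow} reads
\[
\pa_\tau h=-\Div\Big(W(Dh)\,D\Big[\sum_{i,j<n}\pa_{ij}(\varphi\circ O)(-Dh,1)\,\pa_{ij}h+q\Big]\Big).
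\]
Expanding the derivatives, we obtain
\begin{equation}\label{local}
\pa_\tau h+A(Dh):D^4h=b(Dh,D^2h,D^3h)-\Div(W(Dh)Dq).
\end{equation}
Here $A$ and $b$ are smooth in their arguments and in $O$. The operator is uniformly elliptic for $|Dh|\le1$. Every term of $b$ is at least quadratic in $(D^2h,D^3h)$.

We use the following linear facts.

\smallskip
\noindent\textbf{(E)} Let $k\ge2$ and $1\le\Lambda'<\Lambda$. In $Z_\Lambda$ let $F$ be the subgraph of $h$, with $|h|\le\frac12$ and $\|h\|_{C^{k,\alpha}}\le M$. If $\Div\C E(v)=0$ in $Z_\Lambda\setminus\overline F$ and $\C E(v)\nu_F=g$ on the graph, then
\[
\|E(v)\|_{C^{k-1,\alpha}(Z_{\Lambda'}\setminus F)}\le C(k,M,\Lambda,\Lambda')\big(\|E(v)\|_{L^2(Z_\Lambda\setminus F)}+\|g\|_{C^{k-1,\alpha}}\big).
\]
This is the Schauder estimate \cite{ADN}, applied after subtracting the rigid motion given by Korn's inequality.

\smallskip
\noindent\textbf{(P)} Let $\pa_\tau w+A:D^4w=f$, where $A$ is uniformly elliptic and bounded in $L^\infty_\tau C_y^{k,\alpha}$, $k\ge0$. Away from the lateral boundary and the initial time,
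\[
\|w\|_{L^\infty_\tau C_y^{k+4,\alpha}}+\|\pa_\tau w\|_{L^\infty_\tau C_y^{k,\alpha}}\le C\big(\|w\|_{L^\infty}+\|f\|_{L^\infty_\tau C_y^{k,\alpha}}\big).
\]
No regularity in time is required; see \cite{DZ} for $k=0$, and differentiate for $k\geq1$. By the usual localization, the problem with zero initial datum on a closed manifold is uniquely solvable in this class. On time intervals of length at most one, its solution obeys the estimate globally, with a fixed constant and without the term $\|w\|_{L^\infty}$.

\smallskip
\noindent\textbf{(L)} If $A$ is constant and elliptic, $\pa_\tau w+A:D^4w=0$ on $\R^{n-1}\times(0,1]$, and $|w|\le C\tau^{1/8}$, then $w=0$. Indeed, $w(\cdot,\tau)$ is the convolution of $w(\cdot,\tau_0)$ with a Schwartz kernel whose $L^1$ norm does not depend on $\tau-\tau_0$, and we may let $\tau_0\to0$.

\smallskip
For smooth data, (P) and Lemma~\ref{lm:analytic} give the following result. Its proof is in the Appendix.

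\begin{proposition}\label{prop:smooth}
Every smooth $F_0\subset\subset\Om$ is the initial value of a unique maximal smooth solution $(F_t)_{0\le t<T^*}$. Let $t_1\le T^*$ be finite. Suppose that, as $t\uparrow t_1$, both $\rho(F_t)$ and $\dist(F_t,\pa\Om)$ stay away from zero, while $\|V_t\|_\infty$ and each $\|\nabla^kB_{F_t}\|_\infty$ stay bounded. Then $t_1<T^*$.
\end{proposition}

\section{Estimates for the elastic term}\label{sec:elastic}

We first show that a flat boundary cannot concentrate much strain.

\begin{proposition}\label{prop:morrey}
There are universal $\eta\in(0,\frac1{10})$ and $C$ with the following property. Let $F\in\Fl(\eta,R)$ be smooth and $U=\Om\setminus\overline F$. Let $v\in H^1(U;\R^n)$ be smooth up to $\pa F$, with $\Div\C E(v)=0$ in $U$. Assume that for some $K\geq0$
\begin{equation}\label{morreyhyp}
\Big|\int_U\C E(v):E(\phi)\,dx\Big|\le Ks^n\|D\phi\|_\infty
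\end{equation}
whenever $x\in\pa F$, $0<s\le R$ and $\phi\in C_c^\infty(B_s(x);\R^n)$. Then for all such $x$ and $s$,
\[
s^{-n/2}\|E(v)\|_{L^2(U\cap B_s(x))}\le C(R/s)^{1/4}\big(R^{-n/2}\|E(v)\|_{L^2(U)}+K\big).
\]
\end{proposition}

\begin{proof}
By scaling we may take $R=1$. Extend $E(v)$ by zero to $F$ and set
\[
S=\sup_{x\in\pa F,\ 0<s\le1}s^{\frac14-\frac n2}\|E(v)\|_{L^2(B_s(x))}.
\]
This is finite, because $E(v)$ is bounded near $\pa F$. If the proposition fails, there are examples with $\eta_j\to0$, $S_j>0$ and $(\|E(v_j)\|_{L^2}+K_j)/S_j\to0$. Choose $x_j$ and $s_j$ realizing at least half of $S_j$. Then $s_j\to0$.

Put $\tilde F_j=(F_j-x_j)/s_j$ and $E_j(y)=s_j^{1/4}S_j^{-1}E(v_j)(x_j+s_jy)$. We have
\begin{equation}\label{growth}
\int_{B_1}|E_j|^2\ge\frac14,\qquad\int_{B_s(y)}|E_j|^2\le s^{n-\frac12}\quad\text{for }y\in\pa\tilde F_j,\ s\le1/s_j .
\end{equation}
Since $\eta_j\to0$, along a subsequence $d_{\tilde F_j}(y)\to y\cdot e$ locally uniformly, for some unit vector $e$. Let $H=\{y\cdot e>0\}$. By interior regularity we may assume that $E_j$ converges locally smoothly in $H$ to a strain $E(v_\infty)$. On each compact subset of $\{y\cdot e<0\}$ we have $E_j=0$ for large $j$.

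Fix $\Lambda>1>\kappa>0$. For large $j$, the set $B_\Lambda\cap\{|y\cdot e|<\kappa\}$ is covered by $C(\Lambda/\kappa)^{n-1}$ balls of radius $3\kappa$ centered on $\pa\tilde F_j$. By \eqref{growth}, the integral of $|E_j|^2$ over this set is at most $C\Lambda^{n-1}\kappa^{1/2}$. Hence $E_j\to E(v_\infty)\chi_H$ strongly in $L^2_{\rm loc}(\R^n)$. In particular $E(v_\infty)\ne0$.

By Korn's inequality, $v_\infty\in H^1(H\cap B_\Lambda)$ for all $\Lambda$. Since $s_j^{1/4}K_j/S_j\to0$, assumption \eqref{morreyhyp} shows that $v_\infty$ is a weak solution in $H$ with zero traction on $\pa H$. Now (E) at scale $\Lambda$ and \eqref{growth} give
\[
\sup_{H\cap B_\Lambda}|E(v_\infty)|^2\le C\Lambda^{-n}\int_{H\cap B_{3\Lambda}}|E(v_\infty)|^2\le C\Lambda^{-1/2}.
\]
Letting $\Lambda\to\infty$ we find $E(v_\infty)=0$, a contradiction.
\end{proof}

From now on $\eta$ is this constant, and we write
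\[
a(r)=\Big(\frac Rr\Big)^{1/4}R^{-n/2}\|E(w_0)\|_{L^2(\Om)},\qquad
\omega(r)=\Big(\frac rR\Big)^{1/4}\big(1+R^{1-n}\|E(w_0)\|_{L^2(\Om)}^2\big).
\]
For $r\le R$ we have
\begin{equation}\label{omega}
r\,a(r)^2\le(R/r)^{1/4}\,r\,a(r)^2\le\omega(r),\qquad r/R\le\omega(r)^4 .
\end{equation}
Replacing $R$ by $R/2$ or $R/4$ changes $a$ and $\omega$ by universal factors. We do this without further comment.

\begin{lemma}\label{lm:q}
Let $F\in\Fl(\eta,R)$ be smooth. Suppose that, in a chart at scale $r\le R/(2\Lambda)$, it is a subgraph as in {\rm(E)}. Then the function $q$ of \eqref{defq} and the strain satisfy
\[
\|E(u_F)\|_{C^{k-1,\alpha}(Z_{\Lambda'}\setminus F)}\le Ca(r),\qquad\|q\|_{C^{k-1,\alpha}(B'_{\Lambda'})}\le C\omega(r),
\]
where $C=C(k,M,\Lambda,\Lambda')$.
\end{lemma}

\begin{proof}
Combine Proposition~\ref{prop:morrey}, with $K=0$ and $s=2\Lambda r$, with \eqref{enbound}, (E) and \eqref{omega}.
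\end{proof}

Next we compare two sets. We call a smooth set $F$ \emph{$(\de,r)$-regular} if
\[
F\in\Fl(\de,R),\qquad\Theta_6(F,r)\le\de,\qquad\omega(r)\le\de .
\]
For $\de\le\frac1{10}$, Lemma~\ref{lm:geo}(c) and \eqref{omega} then give $\rho(F)\ge r/\de$. For two such sets with $\dd(F^0,F^1)\le\de r$, define
\[
N_r(F^0,F^1)=\max_{0\le j\le4}\ \max_{\{|d_{F^0}|\le r\}}r^j\,|D^j(d_{F^1}-d_{F^0})| ,
\]
computed in the original variables.

\begin{proposition}\label{prop:diff}
Let $\de$ be smaller than a universal constant. Let $F^0,F^1$ be $(\de,r)$-regular with $\dd(F^0,F^1)\le\de r$, and let $N=N_r(F^0,F^1)$. Then
\begin{equation}\label{dN}
\dd(F^0,F^1)\le2N\le C\de r .
\end{equation}
Consider any chart at scale $r$ in which $|d_{F^0}-y_n|\le\de^{1/2}$ on $B_{16}$. There the two sets are subgraphs of functions $h_0,h_1$, and the corresponding functions $q_0,q_1$ satisfy
\begin{equation}\label{qdiff}
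\|h_1-h_0\|_{C^4(B_1')}\le C\frac Nr,\qquad\|q_1-q_0\|_{C^{2,\alpha}(B'_1)}\le C\omega(r)\frac Nr .
\end{equation}
The constant $C$ is universal.
\end{proposition}

\begin{proof}
\textbf{Step 1.} We join the two sets. For $\lambda\in[0,1]$ let $f_\lambda=(1-\lambda)d_{F^0}+\lambda d_{F^1}$ and $F^\lambda=\{f_\lambda<0\}$. The zero set of $f_\lambda$ lies in $\{|d_{F^0}|\le\de r\}$.

In every chart tangent to $\pa F^0$, Lemma~\ref{lm:graph} gives $\|f_\lambda-y_n\|_{C^8(B_{16})}\le C\de$. Hence $N\le C\de r$, and in $Z_8$ the set $F^\lambda$ is the subgraph of a function $h_\lambda$ with $\|h_\lambda\|_{C^8}\le C\de$. The family $F^\lambda$ is smooth, with normal velocity
\[
\psi=-(d_{F^1}-d_{F^0})/|Df_\lambda| .
\]
Thus $|\psi|\le2N$, and \eqref{dN} follows from Lemma~\ref{lm:geo}(d).

The graph representation gives $\beta_{F^\lambda}(s)\le C\de$ for $s\le r$. Lemma~\ref{lm:geo}(a) gives the same bound for $r\le s\le R$. Therefore $F^\lambda\in\Fl(\eta,R/2)$.

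In any chart as in the statement, the bounds on $f_\lambda-y_n$ and $h_\lambda$ hold with $\de^{1/2}$ in place of $\de$. Since $\pa_\lambda h_\lambda=-(d_{F^1}-d_{F^0})/\pa_{y_n}f_\lambda$, in the units of the chart we have
\begin{equation}\label{psi}
\|\psi\|_{C^4}+\|\pa_\lambda h_\lambda\|_{C^4(B_8')}\le CN/r .
\end{equation}
Integration in $\lambda$ gives the first inequality in \eqref{qdiff}.

\smallskip
\noindent\textbf{Step 2.} Fix $\lambda$, and write $u=u_{F^\lambda}$ and $U=\Om\setminus\overline{F^\lambda}$. We claim that
\begin{equation}\label{udotL2}
\|E(\dot u)\|_{L^2(U)}\le C(N/r)\|E(w_0)\|_{L^2(\Om)}.
\end{equation}
Cover $\pa F^\lambda$ by cylinders $Z_1^i$ belonging to charts tangent to $\pa F^0$, so that the larger cylinders $Z^i_2$ have bounded overlap. Take a subordinate partition of unity $\chi_i$ on $\pa F^\lambda$ with $|\nabla\chi_i|\le C/r$.

The integral $\int_{\pa F^\lambda}\chi_i\psi\,\sigma:E(\dot u)$ does not change if we subtract an infinitesimal rigid motion from $\dot u$. We subtract the one given by Korn's inequality in $U\cap Z_2^i$, and integrate by parts as in \eqref{udot}. The trace inequality, \eqref{psi} and (E) for $u$ give the scale invariant bound
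\[
\Big|\int_{\pa F^\lambda}\chi_i\psi\,\sigma:E(\dot u)\,d\Ha\Big|\le C\frac Nr\,\|E(u)\|_{L^2(U\cap Z^i_2)}\|E(\dot u)\|_{L^2(U\cap Z^i_2)} .
\]
Summing over $i$, and using \eqref{udot} with $\phi=\dot u$ and \eqref{enbound}, we obtain \eqref{udotL2}.

\smallskip
\noindent\textbf{Step 3.} Let $a=a(r)$ and $g=\Div_{\pa F^\lambda}(\psi\sigma)$. Lemma~\ref{lm:q} and \eqref{psi} give $|\psi\sigma|\le CaN$ in the original units, and $\|g\|_{C^{2,\alpha}}\le CaN/r$ on the part of $\pa F^\lambda$ in $Z_4$ in each chart.

We check \eqref{morreyhyp} for $\dot u$ with $K=CaN/r$. For $s\ge r$ use the middle term of \eqref{udot} and $\Ha(\pa F^\lambda\cap B_s(x))\le Cs^n/r$. For $s\le r$ use the last term, together with $\Ha(\pa F^\lambda\cap B_s(x))\le Cs^{n-1}$ and $|\phi|\le s\|D\phi\|_\infty$.

Proposition~\ref{prop:morrey}, \eqref{udotL2} and (E) now give
\[
\|E(\dot u)\|_{C^{2,\alpha}(Z_1\setminus F^\lambda)}\le C(R/r)^{1/4}a\,N/r .
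\]
On the graph of $h_\lambda$ we have $\pa_\lambda q_\lambda=r\,\sigma:E(\dot u)+r\,\pa_{y_n}[Q(E(u))]\,\pa_\lambda h_\lambda$. Therefore
\[
\|\pa_\lambda q_\lambda\|_{C^{2,\alpha}(B_1')}\le C(R/r)^{1/4}ra^2\,N/r\le C\omega(r)N/r .
\]
Integration in $\lambda$ completes the proof.
\end{proof}

\section{Short time existence from flat sets}\label{sec:exist}

\begin{theorem}\label{thm:exist}
There are universal constants $\e_0,c_0,C_*>0$, and for each $k\geq0$ a universal constant $C_k$, with the following property. Let $0<\e\le\e_0$, $F_0\in\Fl(\e,R)$ and
\[
T=T(\e,R)=c_0R^4\bigg(\frac{\e}{1+R^{1-n}\|E(w_0)\|_{L^2(\Om)}^2}\bigg)^{16}.
\]
\begin{enumerate}
\item[(i)] There is a smooth solution $(F_t)_{0<t\le T}$ of \eqref{flow} such that $F_t\in\Fl(C_*\e,R/4)$ and
\begin{equation}\label{main}
\dd(F_t,F_0)\le C_*\e\,t^{1/4},\qquad\rho(F_t)\ge\frac{t^{1/4}}{C_*\e},\qquad\|\nabla^kB_{F_t}\|_\infty\le\frac{C_k\,\e}{t^{(k+1)/4}} .
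\end{equation}
\item[(ii)] Let $(F'_t)_{0<t<T'}$ be a smooth solution with $\dd(F'_t,F_0)\to0$ as $t\to0$. If $F_t'\in\Fl(C_*\e_0,R')$ for some $R'>0$ and all small $t$, then $F'_t=F_t$ whenever both are defined.
\item[(iii)] The solutions starting from $F_0,F_0'\in\Fl(\e,R)$ satisfy
\[
\dd(F_t,F'_t)\le2\,\dd(F_0,F_0')+C\,t^{1/8}\,\dd(F_0,F'_0)^{1/2}\qquad\text{for }0<t\le T,
\]
with $C$ universal.
\end{enumerate}
\end{theorem}

By \emph{the solution starting from $F_0$} we mean the maximal smooth continuation of this solution.

\begin{remark}\label{rm:converse}
Flatness is necessary. Suppose that any family of smooth sets satisfies the first two inequalities in \eqref{main}, with $C_*\e\le\frac12$. Lemma~\ref{lm:geo}(a),(b), with $t=s^4$, gives $\beta_{F_0}(s)\le3C_*\e$ for all $s\le T^{1/4}$.

The solutions of \cite{FJM3} are smooth for $t>0$ and bounded in $H^3\subset C^{1,\alpha}$. By (ii) they coincide with ours. We do not claim that the exponent $16$ is optimal.
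\end{remark}

The proof needs three preliminary results.

\begin{lemma}\label{lm:higher}
Let $\de$ be smaller than a universal constant and let $\omega(r)\le\de$. Let $(F_t)$ be a smooth solution on $[r^4/2,r^4]$ such that
\begin{equation}\label{boot}
F_t\in\Fl(\eta,R/2),\qquad\Theta_2(F_t,t^{1/4})\le\de .
\end{equation}
Then at $t=r^4$ we have $\rho(F_t)\ge r/\de$, $\|V_t\|_\infty\le C\de r^{-3}$, and $\Theta_k(F_t,r)\le C_k\de$ for all $k$.
\end{lemma}

\begin{proof}
Lemma~\ref{lm:geo}(c) and \eqref{omega} give $\rho(F_t)\ge t^{1/4}/\de$ on the whole interval. In charts at scale $r$ tangent to $\pa F_t$, Lemmas~\ref{lm:graph} and~\ref{lm:q} give $\|h\|_{C^4}+\|q\|_{C^{2,\alpha}}\le C\de$. Hence $\|V_t\|_\infty\le C\de r^{-3}$ by \eqref{local}, and so $\dd(F_t,F_{r^4})\le C\de r$.

Fix a chart tangent to $\pa F_{r^4}$. By Lemma~\ref{lm:graph} all the sets $F_t$ are subgraphs in $Z_4$, with $\|h(\cdot,\tau)\|_{C^4}\le C\de$ for $\frac12\le\tau\le1$.

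Suppose that $h$ is bounded by $C\de$ in $L^\infty_\tau C_y^{k+3,\alpha}$ on a space-time cylinder. By Lemma~\ref{lm:q}, the right-hand side of \eqref{local} is bounded by $C\de$ in $L^\infty_\tau C_y^{k,\alpha}$ on a smaller one. Then (P) bounds $h$ by $C\de$ in $L^\infty_\tau C_y^{k+4,\alpha}$ on a still smaller one. Induction from $k=0$ concludes the proof.
\end{proof}

\begin{proposition}\label{prop:apriori}
There are universal $\de_1,c_1\in(0,1)$ with the following property. Let $\de\le\de_1$, let $F_0\in\Fl(c_1\de,R)$ be smooth, and let $\omega(T^{1/4})\le c_1\de$. Then $T<T^*$, and for $0<t\le T$
\begin{equation}\label{apriori}
\begin{gathered}
F_t\in\Fl(C\de,R/2),\qquad\dd(F_t,F_0)\le C\de t^{1/4},\qquad\rho(F_t)\ge t^{1/4}/\de,\\
\|V_t\|_\infty\le C\de t^{-3/4},\qquad\Theta_k(F_t,t^{1/4})\le C_k\de .
\end{gathered}
\end{equation}
\end{proposition}

\begin{proof}
The quantities $\Theta_2(F_t,t^{1/4})$, $\dist(F_t,\pa\Om)$ and $\sup_{s\le R/2}\beta_{F_t}(s)$ are continuous on $[0,T^*)$. For the last one this follows from Lemma~\ref{lm:geo}(a),(b). Let $t_1>0$ be the supremum of the times $t<\min\{T,T^*\}$ such that \eqref{boot} holds on $[0,t]$.

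\smallskip
\noindent\textbf{Step 1.} We show that \eqref{apriori} holds on $(0,t_1]$, with constants independent of $c_1$.

For $t<t_1$, Lemma~\ref{lm:higher} gives the last three bounds. Integrating the velocity gives the bound on $\dd(F_t,F_0)$. Lemma~\ref{lm:geo}(b) gives $\beta_{F_t}(s)\le\de$ for $s\le t^{1/4}$. Lemma~\ref{lm:geo}(a) gives $\beta_{F_t}(s)\le\beta_{F_0}(s)+C\de\le C\de$ for $t^{1/4}\le s\le R$. Also $\dist(F_t,\pa\Om)\ge3R/4$.

By Proposition~\ref{prop:smooth} we have $t_1<T^*$, and the bounds hold at $t_1$ by continuity. If $C\de_1<\eta$, the first condition in \eqref{boot} persists beyond $t_1$.

\smallskip
\noindent\textbf{Step 2.} We show that $\Theta_2(F_{t_1},t_1^{1/4})\le\de/2$ if $\de_1$ and $c_1$ are small. This forces $t_1=T$.

Otherwise there are counterexamples with $\de=\de^j\to0$ and $c_1=c^j\to0$. The data $\Om,w_0,R$ may vary with $j$, and we omit this index from the sets. Put $r=t_1^{1/4}$. Choose $x_j\in\pa F_{t_1}$ at which $\max_{i\le2}r^{i+1}|\nabla^iB_{F_{t_1}}|>\de^j/2$.

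Take a chart at scale $r$ centered at a point of $\pa F_0$ nearest to $x_j$. Choose its axis by the flatness of $F_0$ at scale $\Lambda_jr$, where $\Lambda_j=(c^j)^{-1/2}$. This scale is less than $R$ by \eqref{omega}. Step 1 gives
\begin{equation}\label{height}
|d_{F_t}-y_n|\le\big((c^j)^{1/2}+C\tau^{1/4}\big)\de^j\qquad\text{on }B_{\Lambda_j},\quad0\le\tau\le1 .
\end{equation}

Fix $\Lambda$ and $\tau_0>0$. By Step 1 and Lemma~\ref{lm:graph}, for large $j$ and $\tau\in[\tau_0,1]$ the set $F_t$ is the subgraph of a function $h_j(\cdot,\tau)$ in $Z_\Lambda$. The functions $w_j=h_j/\de^j$ are bounded in every $C^k(B_\Lambda')$.

Divide \eqref{local} by $\de^j$. The term containing $b$ is $O(\de^j)$. The term containing $q$ is $O(c^j)$ by Lemma~\ref{lm:q}. In particular $\pa_\tau w_j$ is locally bounded. Along a subsequence the rotations converge, and $w_j\to w$ locally uniformly on $\R^{n-1}\times(0,1]$, together with all space derivatives. The limit solves $\pa_\tau w+A(0):D^4w=0$.

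By \eqref{height} we have $|w|\le C\tau^{1/4}$, so $w=0$ by (L). Thus $\|h_j(\cdot,1)\|_{C^4(B_1')}=o(\de^j)$. In the chart $x_j$ tends to the origin, so this contradicts the choice of $x_j$.
\end{proof}

The next result is the analogue of the separation estimate in \cite{He}.

\begin{proposition}\label{prop:sep}
There is a universal $\de_2>0$ with the following property. Let $0<s<T$ and let $(F_t^0)$, $(F_t^1)$ be smooth solutions on $[s,T]$. Suppose that both sets are $(\de_2,t^{1/4})$-regular and that $\dd(F^0_t,F^1_t)\le\de_2t^{1/4}$, for all $t\in[s,T]$. Then
\[
\dd(F_t^0,F_t^1)\le C\,s^{1/8}t^{1/8}\qquad\text{for }s\le t\le T .
\]
\end{proposition}

\begin{proof}
Let $\kappa(t)=t^{-1/8}N_{t^{1/4}}(F_t^0,F_t^1)$. By \eqref{dN}, $\kappa(t)\le Ct^{1/8}$. We claim that for suitable universal $\de_2$ and $L$,
\begin{equation}\label{halving}
\kappa(t_1)\le\tfrac12\sup_{[t_1/L,\,t_1]}\kappa\qquad\text{whenever }Ls\le t_1\le T .
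\end{equation}
This implies that the supremum of $\kappa$ over $[s,T]$ equals its supremum over the times $t\le Ls$. So $\kappa\le Cs^{1/8}$, and the proposition follows from \eqref{dN}.

If the claim fails, there are counterexamples with $\de_2=\de^j\to0$ and $L=L_j\to\infty$. Put $r=t_1^{1/4}$ and $N_j=N_r(F^0_{t_1},F^1_{t_1})>0$. With $t=\tau t_1$ we have
\begin{equation}\label{Ntau}
N_{t^{1/4}}(F_t^0,F_t^1)\le2\tau^{1/8}N_j\qquad\text{for }1/L_j\le\tau\le1 .
\end{equation}
Choose a point where the maximum defining $N_j$ is attained. Take a chart at scale $r$ tangent to $\pa F^0_{t_1}$ at the projection of this point.

As in Lemma~\ref{lm:higher}, both velocities are bounded by $C\de^jt^{-3/4}$. Hence $\dd(F_t^i,F^0_{t_1})\le C\de^jr$ for $t_1/L_j\le t\le t_1$. Fix $\Lambda$ and $\tau_0>0$. For large $j$ and $\tau\in[\tau_0,1]$, Lemma~\ref{lm:graph} represents $F_t^i$ in $Z_{2\Lambda}$ as the subgraph of a function $h^i_j$, with
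\[
\|h_j^i\|_{C^8}+\|d_{F^i_t}-y_n\|_{C^8}\le C(\Lambda,\tau_0)\de^j .
\]

Set $z_j=r(h_j^1-h_j^0)/N_j$. Proposition~\ref{prop:diff} applies in the charts at scale $t^{1/4}$ that have the same axes and are centered on the graph of $h^0_j$ over $B'_\Lambda$. Together with \eqref{Ntau}, it gives on $B'_\Lambda$
\[
|z_j|\le C\tau^{1/8},\qquad\|z_j\|_{C^4}\le C(\Lambda,\tau_0),\qquad\frac r{N_j}\|q_j^1-q_j^0\|_{C^{2,\alpha}}\le C(\Lambda,\tau_0)\de^j .
\]
The first constant is universal.

Subtract the two equations \eqref{local}. We obtain $\pa_\tau z_j+A(Dh_j^1):D^4z_j=f_j$, where
\begin{align*}
\frac{N_j}{r}f_j={}&\big[A(Dh_j^0)-A(Dh_j^1)\big]:D^4h_j^0+b[h_j^1]-b[h_j^0]\\
&-\Div\Big(\big[W(Dh^1_j)-W(Dh^0_j)\big]Dq_j^0+W(Dh_j^1)D(q_j^1-q_j^0)\Big)
\end{align*}
and $b[h]=b(Dh,D^2h,D^3h)$. Recall that $b$ vanishes to second order, and that $\|q_j^0\|_{C^{2,\alpha}}\le C\de^j$ by Lemma~\ref{lm:q}. It follows that $\|f_j\|_{C^{0,\alpha}(B_\Lambda')}\le C(\Lambda,\tau_0)\de^j$.

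By (P), $z_j$ is locally bounded in $L^\infty_\tau C^{4,\alpha}_y$ and $\pa_\tau z_j$ is locally bounded. A subsequence converges locally uniformly on $\R^{n-1}\times(0,1]$, with four space derivatives. By (L) the limit is zero.

On the other hand, at $\tau=1$ let $d_\lambda$ be the signed distance from the graph of $h_\lambda=(1-\lambda)h_j^0+\lambda h_j^1$. On $B_2$, the derivative $\pa_\lambda d_\lambda$ equals $-(h_j^1-h_j^0)(1+|Dh_\lambda|^2)^{-1/2}$, evaluated at the nearest point of the graph. The nearest point map is bounded in $C^4$. Integrating in $\lambda$, we get
\[
N_j/r\le\|d_{F^1_{t_1}}-d_{F^0_{t_1}}\|_{C^4(B_2)}\le C\|h_j^1-h_j^0\|_{C^4(B_8')}.
\]
Thus $\|z_j(\cdot,1)\|_{C^4(B'_8)}\ge1/C$, a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:exist}}]
\textbf{Step 1.} (Existence) Take smooth sets $F_0^j\in\Fl(C\e,R/2)$ as in Lemma~\ref{lm:approx}. Note that $\omega(T^{1/4})=c_0^{1/16}\e$. If $\e_0$ and $c_0$ are small, Proposition~\ref{prop:apriori} applies with $\de=C\e/c_1$ and with $R/2$ in place of $R$. It gives solutions $F_t^j$ on $[0,T]$ that satisfy \eqref{apriori}.

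The functions $d_{F^j_t}(x)$ are equicontinuous in $(x,t)$. For $t$ away from zero, the reach is bounded below and all derivatives of the curvature are bounded. A subsequence therefore converges smoothly in space, locally uniformly in $t\in(0,T]$, to a family $F_t$.

Near any positive time we may write the sets as normal graphs over a fixed hypersurface. Lemma~\ref{lm:analytic} allows us to pass to the limit in the equation, which then gives smoothness in time. The bounds \eqref{apriori} pass to the limit. This proves (i), with $C_*$ and $C_k$ independent of $\e_0$.

\smallskip
\noindent\textbf{Step 2.} (Dependence on the datum) Decrease $\e_0$ so that $4C_*\e_0\le\de_2$ and all the solutions of Step 1 are $(\de_2,t^{1/4})$-regular, with $R/4$ in place of $R$. Let $\ell>\dd(F_0,F_0')$ and $s=(2\ell/\de_2)^4$. By \eqref{main},
\[
\dd(F_t,F_t')\le\ell+\tfrac12\de_2t^{1/4}.
\]
For $t\le s$ this is at most $2\ell$. For $t\ge s$ it is at most $\de_2t^{1/4}$, and Proposition~\ref{prop:sep} gives $\dd(F_t,F'_t)\le C\ell^{1/2}t^{1/8}$. Letting $\ell\downarrow\dd(F_0,F'_0)$ proves (iii).

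\smallskip
\noindent\textbf{Step 3.} (Uniqueness) Let $(F'_t)$ be as in (ii). Apply Proposition~\ref{prop:apriori} with $\de=C_*\e_0/c_1$ to the smooth initial set $F'_s$, and let $s\to0$. By the uniqueness of smooth solutions, for all small $t$ we get
\[
\dd(F_t',F_0)\le C\e_0t^{1/4},\qquad\Theta_6(F'_t,t^{1/4})\le C\e_0 .
\]
If $\e_0$ is small, Proposition~\ref{prop:sep} applies to $F_t$ and $F_t'$, with $\min\{R,R'\}/4$ in place of $R$. It does so on $[s,t_0]$ for some $t_0>0$ and every $s\in(0,t_0)$. Letting $s\to0$ gives $F_t=F'_t$ for $t\le t_0$. Later times are covered by Proposition~\ref{prop:smooth}.
\end{proof}

We end this section by showing that a scale invariant bound without smallness is not enough. The example is a rescaled form of the loss of embeddedness found in \cite{GI,MS}.

\begin{proposition}\label{prop:sharp}
Let $w_0=0$ and $\varphi=|\cdot|$, and let $G\subset\subset\Om$ be smooth. For small $\lambda>0$ there are smooth diffeomorphisms $\Phi_\lambda$ of $\R^n$, uniformly bi-Lipschitz and equal to the identity outside a ball of radius $C\lambda$, such that the solution starting from $\Phi_\lambda(G)$ has $T^*\le\lambda^4$.
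\end{proposition}

\begin{proof}
Pull a finger out of the half-space $H=\{y_n<0\}$ and bend it until two parts of the boundary almost touch. This gives diffeomorphisms $\Psi_\ell$, for small $\ell>0$, equal to the identity outside a fixed ball. We arrange that the maps $\Psi_\ell|_{\pa H}$ converge smoothly to an immersion as $\ell\to0$. We also arrange that, near the limiting point of contact, the two sheets are the graphs of $\pm(\ell+|z|^4)$ over a fixed ball of $\R^{n-1}$.

Assume that $0\in\pa G$ and $\nu_G(0)=e_n$. Let $\Xi$ be a local diffeomorphism that flattens $\pa G$, with $\Xi(0)=0$ and $D\Xi(0)=I$. Set $\Phi_\lambda=\Xi^{-1}\circ\lambda\Psi_\ell(\cdot/\lambda)\circ\Xi$ near $0$, and extend it by the identity. The curvature of $\lambda^{-1}\Phi_\lambda(\pa G)$ and each of its derivatives are bounded independently of $\ell$ and $\lambda$.

Without elasticity, the proof of Proposition~\ref{prop:smooth} applies to immersed hypersurfaces. Its constants then depend only on these bounds, because the estimate in (P) is local. So the rescaled immersed solutions exist, with uniform bounds on all derivatives, up to a time independent of $\ell$ and $\lambda$.

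We have $\Delta^2|z|^4=8(n^2-1)$. By \eqref{local}, the signed gap between the two sheets at $z=0$ and time $\tau$ is therefore at most
\[
2\ell-16(n^2-1)\tau+C\tau^2+o(1)\qquad\text{as }\lambda\to0 .
\]
Fix $\tau<1$ small, and then fix $\ell$ small. For all small $\lambda$ the gap is negative at time $\tau$. Hence the sheets touch before the original time $\tau\lambda^4$.
\end{proof}

\section{Asymptotic stability}\label{sec:stab}

Let $G\subset\subset\Om$ be smooth, and let $\Gamma_1,\dots,\Gamma_l$ be the components of $\Sigma=\pa G$. We assume that $G$ is \emph{stationary}, that is, $\mu_G$ is constant on each $\Gamma_i$. Fix disjoint tubular neighborhoods $\mathcal N_i$ of the $\Gamma_i$ and put
\[
\mm(F)=\big(|F\cap\mathcal N_i|-|G\cap\mathcal N_i|\big)_{i=1}^l .
\]
This vector is constant along a solution while the boundary stays in $\bigcup_i\mathcal N_i$. This includes $t=0$, since a flat boundary has no density points and hence has zero volume. In this section constants may depend on $G$, on $R$ and on all the data.

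\begin{definition}
The set $G$ is a \emph{local minimizer} if, for some $k$ and some $\gamma>0$, we have $\J(F_h)\ge\J(G)$ for all smooth $h$ with $\|h\|_{C^k}<\gamma$ and $\mm(F_h)=0$. It is a \emph{strict} local minimizer if $k$ and $\gamma$ can be chosen so that equality forces $h=0$.

It is \emph{strictly stable} if the second variation $\pa^2\J(G)[\psi]$, taken along deformations that preserve $\mm$, is positive for every smooth normal velocity $\psi\ne0$ with zero mean on each $\Gamma_i$.
\end{definition}

The proof of Proposition~\ref{prop:LS} shows that strict stability is equivalent to coercivity in $H^1$. It therefore agrees with the notion used in \cite{FJM3}.

\begin{definition}
The set $G$ is \emph{stable} if for all $R,\gamma>0$ there is $\de>0$ with the following property. Whenever
\begin{equation}\label{data}
F_0\in\Fl(\e_0,R),\qquad\dd(F_0,G)\le\de,
\end{equation}
and $\mm(F_0)=0$, the solution exists for all times and satisfies $\dd(F_t,G)\le\gamma$.

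It is \emph{asymptotically stable} if, in addition, $\de$ can be chosen so that $\dd(F_t,G)\to0$. It is \emph{exponentially stable} if $\de$ can be chosen so that also $\dd(F_t,G)\le Ce^{-ct}$, with $C,c>0$ independent of $F_0$.
\end{definition}

\begin{theorem}\label{thm:stab}
Let $G\subset\subset\Om$ be a smooth stationary set.
\begin{enumerate}
\item[(a)] $G$ is exponentially stable if and only if it is strictly stable. In that case, for every $R$ there is $\de>0$ such that every solution satisfying \eqref{data} is global, whatever the value of $\mm(F_0)$. It converges exponentially fast to the unique stationary set $F_\infty$ that is $C^{2,\alpha}$-close to $G$ and has $\mm(F_\infty)=\mm(F_0)$.
\end{enumerate}
Assume now that $\varphi$ is real analytic away from the origin.
\begin{enumerate}
\item[(b)] $G$ is stable if and only if it is a local minimizer. In that case, for every $R$ and small $\de$, every solution satisfying \eqref{data} and $\mm(F_0)=0$ converges to a stationary set $F_\infty$ with $\J(F_\infty)=\J(G)$. The rate is at least a negative power of $t$.
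\item[(c)] $G$ is asymptotically stable if and only if it is a strict local minimizer.
\end{enumerate}
In all cases $\pa F_t$ is eventually a normal graph over $\Sigma$, and the convergence holds in $C^k$ for every $k$.
\end{theorem}

By Remark~\ref{rm:examples}, for $n=3$ part (a) already replaces the $H^3$ smallness required in \cite{FJM3} by $H^2$ smallness.

To make the constraints linear, we describe $F_h$ by the function
\[
v(x)=\int_0^{h(x)}\det\big(I+sB_G(x)\big)\,ds .
\]
The map $h\mapsto v$ is an analytic change of variables near $0$, and $\mm(F_h)=(\int_{\Gamma_i}v)_i$.

Let $X=C^{2,\alpha}(\Sigma)$ and $Y=C^{0,\alpha}(\Sigma)$. Let $X_0$ and $Y_0$ be the subspaces of functions with zero mean on each $\Gamma_i$. On them we also use the norms
\[
\|\psi\|_1=\|\nabla\psi\|_{L^2(\Sigma)},\qquad\|f\|_{-1}=\|(-\Delta_\Sigma)^{-1}f\|_1 .
\]
Put $\mathcal E(v)=\J(F_h)$. Let $\mathcal M(v)\in Y_0$ be $\mu_{F_h}\circ X_h$ minus its mean on each $\Gamma_i$. By Lemma~\ref{lm:analytic}, $\mathcal E$ and $\mathcal M$ are smooth near $0\in X$, and they are analytic if $\varphi$ is. By \eqref{firstvar},
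\[
D\mathcal E(v)\psi=\int_\Sigma\mathcal M(v)\psi\,d\Ha\qquad\text{for }\psi\in X_0 .
\]

Hence $\mathcal L(v)=D\mathcal M(v)|_{X_0}$ is symmetric for the $L^2$ product, and $\pa^2\J(G)[\psi]=\int_\Sigma\psi\,\mathcal L(0)\psi$. By Lemma~\ref{lm:analytic}, $\mathcal L(0)$ differs from $-\Div_\Sigma(D^2\varphi(\nu_G)\nabla\,\cdot\,)$ by an operator that is bounded from $C^{k,\alpha}$ to $C^{k-1,\alpha}$ for all $k\ge2$. So $\mathcal L(0):X_0\to Y_0$ is Fredholm of index zero, and its kernel consists of smooth functions.

The next lemma transfers H\"older bounds to the energy norms. It is a case of the Krein--Lax theorem on symmetrizable operators \cite{La}, and we recall its proof in the Appendix.

\begin{lemma}\label{lm:lax}
If $\mathcal A:X_0\to Y_0$ is bounded and $L^2$-symmetric, then $\|\mathcal A\psi\|_{-1}\le C\|\mathcal A\|\,\|\psi\|_1$. If $\mathcal A$ is also invertible, then $\|\psi\|_1\le C\|\mathcal A^{-1}\|\,\|\mathcal A\psi\|_{-1}$.
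\end{lemma}

\begin{proposition}\label{prop:LS}
The following hold in a sufficiently small ball $\mathcal U\subset X$ centered at $0$.
\begin{enumerate}
\item[(i)] Let $G$ be strictly stable. For every small $m\in\R^l$ there is a unique $v_m\in\mathcal U$ with $\mathcal M(v_m)=0$ and $\int_{\Gamma_i}v_m=m_i$. It satisfies $\|v_m\|_X\le C|m|$, and
\[
c\|v-v_m\|_1^2\le\mathcal E(v)-\mathcal E(v_m)\le C\|\mathcal M(v)\|_{-1}^2\qquad\text{for }v\in\mathcal U\cap(v_m+X_0).
\]
\item[(ii)] Let $\varphi$ be analytic. There is $\theta\in(0,\frac12)$ such that
\[
|\mathcal E(v)-\mathcal E(0)|^{1-\theta}\le C\|\mathcal M(v)\|_{-1}\qquad\text{for }v\in\mathcal U\cap X_0 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The kernel of $\mathcal L(0)$ is trivial, so $\mathcal L(0)$ is invertible. The implicit function theorem gives $v_m$.

By Lemma~\ref{lm:lax}, the operator $(-\Delta_\Sigma)^{-1}\mathcal L(0)$ extends to the completion of $X_0$ in $\|\cdot\|_1$. The extension is bounded, self-adjoint, nonnegative and bounded below, and hence coercive. Applying the lemma to $\mathcal L(v)-\mathcal L(0)$, we get
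\[
\int_\Sigma\psi\,\mathcal L(v)\psi\,d\Ha\ge2c\|\psi\|_1^2\qquad\text{for }v\in\mathcal U,\ \psi\in X_0 .
\]
Thus $\mathcal E$ is uniformly convex on $\mathcal U\cap(v_m+X_0)$, and
\[
c\|v-v_m\|_1^2\le\mathcal E(v)-\mathcal E(v_m)\le\|\mathcal M(v)\|_{-1}\|v-v_m\|_1 .
\]
This gives the stated inequalities and the uniqueness of $v_m$.

(ii) We use the Lyapunov--Schmidt reduction of \cite{Si}. Let $\Pi$ be the $L^2$ projection onto $\mathcal K=\ker\mathcal L(0)$. The operator $\mathcal L(0)+\Pi$ is injective by symmetry, and hence invertible. So $\mathcal M+\Pi:X_0\to Y_0$ has an analytic local inverse $\Psi$.

Given a small $v\in X_0$, let $\bar v=\Psi(\Pi v)$ and $v^s=\bar v+s(v-\bar v)$. Then
\[
\mathcal M(v)=(\mathcal M+\Pi)(v)-(\mathcal M+\Pi)(\bar v)=\Big(\Pi+\int_0^1\mathcal L(v^s)\,ds\Big)(v-\bar v).
\]
The last operator is symmetric and close to $\mathcal L(0)+\Pi$. Lemma~\ref{lm:lax} gives $\|v-\bar v\|_1\le C\|\mathcal M(v)\|_{-1}$. It then gives $\|\mathcal M(v^s)\|_{-1}\le C\|\mathcal M(v)\|_{-1}$ for $0\le s\le1$. Consequently
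\[
|\mathcal E(v)-\mathcal E(\bar v)|\le C\|\mathcal M(v)\|_{-1}^2 .
\]

The function $f=\mathcal E\circ\Psi$ is analytic near $0$ in the finite dimensional space $\mathcal K$. The inequality of \L ojasiewicz \cite{Lo} states that $|f-f(0)|^{1-\theta}\le C|Df|$ near $0$, for some $\theta\in(0,\frac12)$. Hence
\[
|\mathcal E(\bar v)-\mathcal E(0)|^{1-\theta}\le C|Df(\Pi v)|\le C\|\mathcal M(\bar v)\|_{-1}\le C\|\mathcal M(v)\|_{-1}.
\]
The last two displays prove (ii).
\end{proof}

The class $\Fl(\e_0,R)$ grows as $R$ decreases. We may therefore assume that $R$ is so small that $\Fl(\e_0,R)$ contains all the sets given by $v\in\mathcal U$. Let $T=T(\e_0,R)$.

\begin{lemma}\label{lm:close}
There is $\gamma_0>0$ with the following property. Let $F_0\in\Fl(\e_0,R)$ and $t_1\ge0$. Suppose that the solution exists and satisfies $\dd(F_t,G)\le\gamma\le\gamma_0$ on $[0,t_1]$. Then it exists up to time $t_1+T/2$. For $T/2\le t\le t_1+T/2$ it is described by a function $v(t)\in\mathcal U$, and
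\[
\|v(t)\|_{C^k}\le C_k\gamma^{1/4}\qquad\text{for every }k .
\]
\end{lemma}

\begin{proof}
Compare the solution with the constant solution $G$. Theorem~\ref{thm:exist}(iii) gives
\begin{equation}\label{early}
\dd(F_t,G)\le C\,\dd(F_0,G)^{1/2}\qquad\text{for }t\le T .
\end{equation}
For $T/2\le t\le T$, by \eqref{main}, the function $d_{F_t}$ is bounded in every $C^k$ on a fixed neighborhood of $\Sigma$. Interpolation gives $\|d_{F_t}-d_G\|_{C^k}\le C_k\gamma^{1/4}$ there. The implicit function theorem yields the conclusion on $[T/2,T]$.

In particular $F_t\in\Fl(\e_0,R)$ at these times. So we may restart from any of them that does not exceed $t_1$, and proceed by induction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:stab}}]
\textbf{Step 1.} (Preliminary estimates) While $v(t)\in\mathcal U$, we have for every smooth function $\phi$ on $\Sigma$
\[
\int_\Sigma\pa_tv\,\phi\,d\Ha=-\int_{\pa F_t}\nabla\mu_{F_t}\cdot\nabla(\phi\circ X_h^{-1})\,d\Ha .
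\]
This identity and the Poincar\'e inequality give
\begin{equation}\label{two}
\|\pa_tv\|_{-1}\le C\mathcal D^{1/2},\qquad\|\mathcal M(v)\|_{-1}\le C\mathcal D^{1/2}.
\end{equation}

Fix $\gamma\le\gamma_0$ and assume \eqref{data}. Let $t_*$ be the supremum of the times up to which the solution exists and $\dd(F_t,G)\le\gamma$. If $\de$ is small, \eqref{early} gives $t_*\ge T$. Lemma~\ref{lm:close} with $t_1=0$ gives $\|v(T/2)\|_X\le C\de^{1/4}$. On $[T/2,t_*)$ we have $v(t)\in\mathcal U$, with bounds in every $C^k$.

Suppose we show that $v(t)$ is small in $H^{-1}(\Sigma)$ on $[T/2,t_*)$, uniformly as $\de\to0$. Then interpolation gives $\dd(F_t,G)\le C\|v(t)\|_\infty\le\gamma/2$ there, for small $\de$. By Lemma~\ref{lm:close} this forces $t_*=\infty$. In the same way, convergence in $H^{-1}$ implies convergence in every $C^k$, and exponential or power rates remain of the same type.

\smallskip
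\noindent\textbf{Step 2.} (Strictly stable sets) Let $m=\mm(F_0)$, so that $|m|\le C\de$. Put $\mathsf e(t)=\mathcal E(v(t))-\mathcal E(v_m)$. By \eqref{dissip}, \eqref{two} and Proposition~\ref{prop:LS}(i), we have $\mathsf e\ge0$ and $\mathsf e'\le-c\,\mathsf e$ on $[T/2,t_*)$. Therefore
\[
\|v(t)-v_m\|_1^2\le C\de^{1/4}e^{-ct}.
\]
By Step 1, $t_*=\infty$ and $v(t)\to v_m$ exponentially fast in every $C^k$. Since $v_m=0$ when $m=0$, the set $G$ is exponentially stable.

\smallskip
\noindent\textbf{Step 3.} (Local minimizers) Let $\varphi$ be analytic, $G$ a local minimizer and $\mm(F_0)=0$. If $\gamma$ is small, Lemma~\ref{lm:close} shows that $\mathsf e(t)=\mathcal E(v(t))-\mathcal E(0)$ is nonnegative on $[T/2,t_*)$. While $\mathsf e>0$, Proposition~\ref{prop:LS}(ii) and \eqref{two} give
\[
-\frac d{dt}\mathsf e^\theta=\theta\,\mathsf e^{\theta-1}\mathcal D\ge c\,\mathcal D^{1/2}\ge c\|\pa_tv\|_{-1},\qquad\mathsf e'\le-c\,\mathsf e^{2-2\theta}.
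\]
If $\mathsf e$ vanishes at some time, the solution is constant from then on. In either case
\[
\|v(t')-v(t)\|_{-1}\le C\mathsf e(t)^\theta\qquad\text{for }T/2\le t\le t'<t_* .
\]
Thus $\|v(t)\|_{-1}\le C\de^{\theta/4}$, and $t_*=\infty$ by Step 1. So $G$ is stable.

Moreover $\mathsf e(t)\le Ct^{-1/(1-2\theta)}$. Hence $v(t)$ converges at a power rate to some $v_\infty$ with $\mathcal E(v_\infty)=\mathcal E(0)$. The limit is stationary, because $\mathcal D$ is integrable at infinity. We also have $\|v_\infty\|_{C^k}\le C_k\gamma^{1/4}$. If $G$ is a strict local minimizer and $\gamma$ is small, this forces $v_\infty=0$, and $G$ is asymptotically stable.

\smallskip
\noindent\textbf{Step 4.} (Necessity in (b) and (c)) Suppose that $G$ is stable but is not a local minimizer. Then there are smooth $v(0)\in\mathcal U\cap X_0$, arbitrarily small, with $\J(F_0)<\J(G)$. By stability and Lemma~\ref{lm:close}, $v(t)\in\mathcal U$ for all $t\ge T/2$.

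Since $\J\ge0$, there are $t_j\to\infty$ with $\mathcal D(t_j)\to0$. Proposition~\ref{prop:LS}(ii) and \eqref{two} give $\J(F_{t_j})\to\J(G)$. This contradicts the monotonicity of the energy.

Now let $G$ be asymptotically stable. It is a local minimizer by what we have just proved. If it is not strict, there are sets $F_h\ne G$, arbitrarily close to $G$ in any $C^k$, with the same volumes and the same energy. These are local minimizers too, and hence stationary. The corresponding constant solutions do not converge to $G$, a contradiction.

\smallskip
\noindent\textbf{Step 5.} (Necessity in (a)) Let $G$ be exponentially stable. Solutions with small smooth data $v(0)\in X_0$ converge smoothly to $G$ by Step 1. Their energy therefore decreases to $\J(G)$. Hence $G$ is a local minimizer and $\pa^2\J(G)\ge0$.

Suppose that $\pa^2\J(G)[\psi]=0$ for some smooth $\psi\in X_0\setminus\{0\}$. Start the flow from $v(0)=s\psi$, with $s>0$ small. Then
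\[
\int_0^\infty\mathcal D\,dt=\mathcal E(s\psi)-\mathcal E(0)\le Cs^3 .
\]
Let $\zeta\in C_c^\infty(\R^n)$ be an extension of $\psi$ that is constant along the normals near $\Sigma$. Put $I(t)=\int_{F_t}\zeta-\int_G\zeta$. Then
\[
I(0)=s\|\psi\|_{L^2}^2,\qquad|I(t)|\le Ce^{-ct},\qquad|I'(t)|=\Big|\int_{\pa F_t}\nabla\mu_{F_t}\cdot\nabla\zeta\,d\Ha\Big|\le C\mathcal D^{1/2}.
\]
The last bound holds because the energy controls the area. It follows that
\[
s\|\psi\|^2_{L^2}\le Ce^{-ct}+C(ts^3)^{1/2}\qquad\text{for all }t>0 .
\]
Taking $t=s^{-1/2}$ and letting $s\to0$ gives a contradiction. So $G$ is strictly stable.
\end{proof}

\section{Evolution of epitaxially strained elastic films}\label{sec:films}

In the film model of \cite{FFLM} and \cite[Section~6]{FJM3}, the ambient space is $\mathbb T^{n-1}\times(0,\infty)$ and $F$ is the region above the film. The datum is $w_0(x)=e_0(x',0)$, and $u_F-w_0$ is periodic and vanishes on $\{x_n=0\}$.

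Our proofs use Euclidean geometry only in balls of radius comparable to $R$. They apply to this setting if $R$ is small compared with the period. One replaces $\|E(w_0)\|_{L^2(\Om)}$ by the norm over a slab containing the $R$-neighborhood of the initial film. Thus Theorems~\ref{thm:exist} and~\ref{thm:stab} hold for films in every dimension. The initial profile need not be a graph.

Horizontal translations preserve both energy and volume. So $\pa^2\J(G)[\nu_G\cdot e_i]=0$ for every stationary $G$ and every $i<n$. Unless the free boundary is horizontal, one of these functions is nonzero, and $G$ is not strictly stable. Such configurations are covered by Theorem~\ref{thm:stab}(b): for analytic $\varphi$ they are stable exactly when they are local minimizers.

\section{Appendix: technical lemmas}

\begin{proof}[Proof of Lemma~\ref{lm:approx}]
We use a variant of the mollification described in \cite{He}. For $r\le R/40$, let $f$ be the convolution of $d_F$ with a radial mollifier supported in $B_r$, and let $F^r=\{f<0\}$. Outside $\{|d_F|\le r\}$ the functions $f$ and $d_F$ have the same sign.

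At each point of $\pa F$ there is a chart at scale $r$ with $|d_F-y_n|\le40\e$ on $B_{40}$. Convolution preserves affine functions, so $\|f-y_n\|_{C^2(B_{39})}\le C\e$. Thus $F^r$ is smooth, and in $Z_{20}$ it is the subgraph of a function with $C^2$ norm at most $C\e$. This gives $\beta_{F^r}(s)\le C\e$ for $s\le r$.

In the same cylinder, both $F$ and $F^r$ lie between the half-spaces $\{y_n<\mp C\e\}$. Hence $\dd(F^r,F)\le C\e r$. Lemma~\ref{lm:geo}(a) now gives $\beta_{F^r}(s)\le C\e$ for $r\le s\le R$. Let $r\to0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:analytic}]
Let $\pi$ be the projection onto $\Sigma$, and let $\mathcal N\subset\subset\Om$ be a small tubular neighborhood of $\Sigma$. Take $\chi\in C_c^\infty(\mathcal N)$ equal to one near $\Sigma$. For $h$ small in $C^1$, the map $\Phi_h=\mathrm{id}+\chi\,(h\nu_G)\circ\pi$ is a diffeomorphism that takes $G$ to $F_h$.

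Let $U$ be the union of the components of $\Om\setminus\overline G$ that touch $\pa_D\Om$. The function $v_h=u_{F_h}\circ\Phi_h$ is determined by its Dirichlet datum and by
\[
\int_U\mathbb A_hDv_h:D\phi\,dx=0\qquad\text{for all $\phi\in H^1(U;\R^n)$ vanishing on }\pa_D\Om .
\]
Here $\mathbb A_h$ is a rational function of $D\Phi_h$. It therefore depends analytically on $h\in C^{k,\alpha}$, with values in $C^{k-1,\alpha}$. It does not depend on $h$ outside the support of $\chi$.

Fix $h_0$. Let $f\in C^{k-1,\alpha}(\overline U)$ be a matrix field that vanishes outside the support of $\chi$. Let $Sf$ be the solution, with zero Dirichlet datum, of
\[
\int_U\mathbb A_{h_0}D(Sf):D\phi\,dx=\int_Uf:D\phi\,dx .
\]
Korn's inequality, the Lax--Milgram lemma and the Schauder estimates show that $S$ is bounded into $H^1(U)\cap C^{k,\alpha}(\overline{U\cap\mathcal N})$. We have
\[
v_h=v_{h_0}-S\big[(\mathbb A_h-\mathbb A_{h_0})Dv_h\big].
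\]
For $h$ near $h_0$ this equation is solved by a Neumann series in that space. Hence $v_h$ is analytic in $h$, and both assertions follow.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
For normal graphs over $\Sigma=\pa F_0$, equation \eqref{flow} has the form
\[
\pa_th+A(x,h,\nabla h):\nabla^4h=\mathcal B(h),\qquad h(0)=0,
\]
with $A$ uniformly elliptic for $h$ small in $C^1$. By Lemma~\ref{lm:analytic}, $\mathcal B$ is smooth from $C^{k+3,\alpha}$ to $C^{k,\alpha}$ for every $k\ge0$, on functions that are small in $C^1$. By (E) and \eqref{enbound} it is bounded on bounded sets.

Consider the functions with $h(0)=0$ and
\[
\|h\|_{L^\infty(0,T;C^{4,\alpha})}+\|\pa_th\|_{L^\infty(0,T;C^{0,\alpha})}\le M .
\]
By interpolation, $\sup_t\|h\|_{C^{3,\alpha}}$ is at most $CT^{1/4}$ times this norm. Let $A_0=A(x,0,0)$, and map $h$ to the solution $\tilde h$ of
\[
\pa_t\tilde h+A_0:\nabla^4\tilde h=\big(A_0-A(x,h,\nabla h)\big):\nabla^4h+\mathcal B(h),\qquad\tilde h(0)=0 .
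\]
By (P), for small $T$ this map has Lipschitz constant at most $C(1+M)T^{1/4}$. The image of $0$ is bounded independently of $T\le1$. Choosing $M$ large and then $T$ small, we obtain a unique fixed point.

If $h\in L^\infty C^{k+4,\alpha}$, then the coefficients and $\mathcal B(h)$ lie in $L^\infty C^{k+1,\alpha}$. So (P) gives $h\in L^\infty C^{k+5,\alpha}$. Thus $h$ is smooth in space, and by the equation also in time. Any smooth solution lies in one of the above balls for a short time, which gives uniqueness.

Under the bounds in the last assertion, $F_t$ converges smoothly as $t\uparrow t_1$ to a smooth set compactly contained in $\Om$. Restarting from this set extends the solution.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:lax}]
The operator $S=(-\Delta_\Sigma)^{-1}\mathcal A$ is bounded on $X_0$, with $\|S\|\le C\|\mathcal A\|$. It is symmetric for the scalar product of $\|\cdot\|_1$, and $\|S\psi\|_1=\|\mathcal A\psi\|_{-1}$.

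If $\|\psi\|_1=1$, symmetry gives $\|S^i\psi\|_1^2\le\|S^{2i}\psi\|_1$ for all $i$. Therefore
\[
\|S\psi\|_1\le\|S^{2^j}\psi\|_1^{2^{-j}}\le(C\|\psi\|_X)^{2^{-j}}\|S\| .
\]
Letting $j\to\infty$ proves the first assertion. The same argument for $S^{-1}$ proves the second.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aa} E. Aamari, J. Kim, F. Chazal, B. Michel, A. Rinaldo, L. Wasserman, \emph{Estimating the reach of a manifold}, Electron. J. Stat. 13 (2019).

\bibitem{AK} P.-A. Absil, K. Kurdyka, \emph{On the stable equilibrium points of gradient systems}, Systems Control Lett. 55 (2006).

\bibitem{AFJM} E. Acerbi, N. Fusco, V. Julin, M. Morini, \emph{Nonlinear stability results for the modified Mullins--Sekerka and the surface diffusion flow}, J. Differential Geom. 113 (2019).

\bibitem{ADN} S. Agmon, A. Douglis, L. Nirenberg, \emph{Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II}, Comm. Pure Appl. Math. 17 (1964).

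\bibitem{BW} S.-S. Byun, L. Wang, \emph{The conormal derivative problem for elliptic equations with BMO coefficients on Reifenberg flat domains}, Proc. London Math. Soc. 90 (2005).

\bibitem{CHN} K. Chen, R. Hu, Q.-H. Nguyen, \emph{Well-posedness for local and nonlocal quasilinear evolution equations in fluids and geometry}, arXiv:2407.05313.

\bibitem{CFS} R. Chill, E. Fa\v sangov\'a, R. Sch\"atzle, \emph{Willmore blowups are never compact}, Duke Math. J. 147 (2009).

\bibitem{DDKK} D. De Gennaro, A. Diana, A. Kubin, A. Kubin, \emph{Stability of the surface diffusion flow and volume-preserving mean curvature flow in the flat torus}, Math. Ann. 390 (2024).

\bibitem{DFM} A. Diana, N. Fusco, C. Mantegazza, \emph{Stability for the surface diffusion flow}, arXiv:2304.04011.

\bibitem{DZ} H. Dong, H. Zhang, \emph{Schauder estimates for higher-order parabolic systems with time irregular coefficients}, Calc. Var. Partial Differential Equations 54 (2015); arXiv:1307.5013.

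\bibitem{EMS} J. Escher, U. F. Mayer, G. Simonett, \emph{The surface diffusion flow for immersed hypersurfaces}, SIAM J. Math. Anal. 29 (1998).

\bibitem{FFLM} I. Fonseca, N. Fusco, G. Leoni, M. Morini, \emph{Motion of three-dimensional elastic films by anisotropic surface diffusion with curvature regularization}, Anal. PDE 8 (2015).

\bibitem{FJM2} N. Fusco, V. Julin, M. Morini, \emph{The surface diffusion flow with elasticity in the plane}, Comm. Math. Phys. 362 (2018).

\bibitem{FJM3} N. Fusco, V. Julin, M. Morini, \emph{The surface diffusion flow with elasticity in three dimensions}, Arch. Ration. Mech. Anal. 237 (2020); arXiv:1810.10749.

\bibitem{GG} H. Garcke, M. G\"o\ss wein, \emph{Non-linear stability of double bubbles under surface diffusion}, arXiv:1910.01041.

\bibitem{GI} Y. Giga, K. Ito, \emph{On pinching of curves moved by surface diffusion}, Commun. Appl. Anal. 2 (1998).

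\bibitem{He} O. Hershkovits, \emph{Mean curvature flow of Reifenberg sets}, Geom. Topol. 21 (2017); arXiv:1412.4799.

\bibitem{KL} H. Koch, T. Lamm, \emph{Geometric flows with rough initial data}, Asian J. Math. 16 (2012).

\bibitem{Ku} A. Kubin, \emph{On variational scheme modeling the anisotropic surface diffusion with elasticity in the plane}, arXiv:2506.14423.

\bibitem{La} P. D. Lax, \emph{Symmetrizable linear transformations}, Comm. Pure Appl. Math. 7 (1954).

\bibitem{LS} J. LeCrone, G. Simonett, \emph{On quasilinear parabolic equations and continuous maximal regularity}, arXiv:1808.01032.

\bibitem{Lo} S. \L ojasiewicz, \emph{Une propri\'et\'e topologique des sous-ensembles analytiques r\'eels}, in Les \'Equations aux D\'eriv\'ees Partielles, CNRS, Paris, 1963.

\bibitem{MS} U. F. Mayer, G. Simonett, \emph{Self-intersections for the surface diffusion and the volume-preserving mean curvature flow}, Differential Integral Equations 13 (2000).

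\bibitem{Si} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).

\end{thebibliography}

\end{document}
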